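\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmrk}[thm]{Remark}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Samp}{Samp}
\DeclareMathOperator{\Tab}{Tab}
\DeclareMathOperator{\poly}{poly}

\title{Samplers and Expanders for All Normed Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Xun and Zuckerman (CCC'25) defined averaging samplers for functions with values in an arbitrary normed space, and left open their construction beyond the case of matrices. We solve this problem for all normed spaces at once. For every $m$ and every power of two $\nu$, we give an explicit sampler that picks $\nu$ points of $\zo^m$ using $m+O(\nu\log^4\nu)$ random bits. In every norm and every moment, its error is at most twice the worst-case error of $\nu$ independent points. The additive term cannot be reduced to $o(\nu)$. For each class of spaces of given Rademacher type, this yields samplers with optimal sample complexity, and samplers with polynomially many samples and nearly optimal randomness.

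The same construction gives explicit $5$-regular graphs whose Poincar\'e constant is $O(T^{2p'}\log^8(2T))$ in every space of type $p>1$ with constant $T$, where $p'=p/(p-1)$. No family of bounded degree can improve this by more than the logarithmic factor. Expanders for all such spaces were first obtained by Lafforgue (J.~Topol.~Anal.'09) from a strengthening of property~(T). Our proof is elementary, and uses nothing about the space except the error of independent sampling.
\end{abstract}

\section{Introduction}
\subsection{Averaging samplers}

An averaging sampler, in the sense of Bellare and Rompel \cite{BR94}, replaces the independent points of a Monte Carlo estimate by correlated points generated from few random bits. The classical theory, surveyed by Goldreich \cite{Gol11}, concerns functions with values in $[0,1]$. Often the quantity to be averaged is a vector, and the error is measured in some norm.

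\begin{defn}[Xun and Zuckerman \cite{XZ25}]\label{def:sampler}
Let $X$ be a normed space. A map $\Samp:\zo^n\to(\zo^m)^D$ is a \emph{$(\delta,\eps)$ $X$-sampler} if every $f:\zo^m\to X$ with $\max_z\norm{f(z)}\le1$ satisfies
\[
\Pr_{x\in\zo^n}\Bigl[\Bigl\lVert\frac1D\sum_{i=1}^Df(\Samp(x)_i)-\E f\Bigr\rVert>\eps\Bigr]\le\delta .
\]
We call $n$ its \emph{randomness complexity} and $D$ its \emph{sample complexity}. It is \emph{explicit} if each sample can be computed in time $\poly(n,m,\log D)$.
\end{defn}

How well independent samples perform is governed by the Rademacher type of $X$ (Definition~\ref{def:type}). For example, if $X$ has type $2$ with constant $T$, then $O((T^2+\log(1/\delta))/\eps^2)$ independent samples suffice, whatever the dimension of $X$. They cost $m$ random bits each.

Derandomizations of this bound have depended on special features of the norm. For matrices with the spectral norm, Garg, Lee, Song, and Srivastava \cite{GLSS18} extended Gillman's Chernoff bound for expander walks \cite{Gil98}. Xun and Zuckerman \cite{XZ25} reduced the randomness further using matrix moment inequalities, and Cheng and Wu \cite{CW26} reached almost optimal parameters using quantum-proof extractors. Naor, Rao, and Regev \cite{NRR20} proved dimension-free bounds for expander walks in Hilbert and $L_p$ spaces, and asked which other spaces allow them. Rao \cite{Rao25} treated general spaces, matching independent samples once the length of the walk exceeds a threshold that depends on the space. The construction of samplers for other normed spaces is posed as a problem in \cite[Section~1.3]{XZ25}. Table~\ref{tab} collects the bounds for type $2$.

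\begin{table}[ht]
\centering\small
\caption{Samplers for spaces of type $2$ with constant $T$. Here $t=T^2+\log(1/\delta)$ and $\alpha>0$ is any constant. For $d\times d$ matrices $t=\Theta(\log(d/\delta))$. The bounds of \cite{XZ25,CW26} assume $\delta\le\eps$, and the lower bounds assume that $m$ is large.}\label{tab}
\medskip
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|c|c|}\hline
Method & Spaces & Randomness complexity & Sample complexity\\\hline
Independent samples & all & $O(mt/\eps^2)$ & $O(t/\eps^2)$\\\hline
Pairwise independence \cite{CG89} & Hilbert & $O(m+\log(1/\delta\eps))$ & $O(1/\delta\eps^2)$\\\hline
Expander walk \cite{GLSS18} & matrices & $m+O(t/\eps^2)$ & $O(t/\eps^2)$\\\hline
Composition \cite{XZ25} & matrices & $m+\tilde O(t)$ & $O((t/\eps^2)^{1+\alpha})$\\\hline
Quantum-proof extractors \cite{CW26} & matrices & $m+O(t)$ & $O((t/\eps^2)^{1+\alpha})$\\\hline\hline
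Corollary~\ref{cor:optimal} & all & $m+\tilde O(t/\eps^2)$ & $O(t/\eps^2)$\\\hline
Corollary~\ref{cor:tradeoff} & all & $m+\poly(t)\log(1/\eps)$ & $O(t/\eps^{2+\alpha})$\\\hline
Theorem~\ref{thm:fewbits} & all & $m+O(\log(1/\delta)+T^{2+\alpha}\log(1/\eps))$ & $\poly(t/\eps)$\\\hline\hline
Lower bound, \cite{CEG95} and \S\ref{sec:lower} & all & $m+\Omega(\log(1/\delta)+T^2\log(1/\eps))-\log D$ & $\Omega(t/\eps^2)$\\\hline
\end{tabular}
\end{table}

Our main result is that no special feature of the norm is needed. One sampler, which does not depend on the space, competes with independent sampling in all of them. It also applies to unbounded functions, since it only needs the moment in question to be bounded.

\begin{thm}[Informal version of Theorem~\ref{thm:main}]\label{thm:intro}
For every $m$ and every power of two $\nu$, there is an explicit sampler with $\nu$ samples in $\zo^m$ and randomness complexity $m+O(\nu\log^4\nu)$ with the following property. For every normed space $X$ and every $q\ge1$, its worst-case $L_q$ error on $X$-valued functions of unit $L_q$ norm and mean zero is at most twice that of $\nu$ independent samples.
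\end{thm}

Thus, after the first point, polylogarithmically many random bits per point suffice. Some constant number of bits per point is necessary (Remark~\ref{rem:linear}). If we know the type of the space and allow more samples, the randomness can be reduced much further.

\begin{thm}[Informal version of Corollary~\ref{cor:optimal} and Theorem~\ref{thm:fewbits}]
Fix $p\in(1,2]$ and $\alpha>0$, and let $p'=p/(p-1)$. The class of spaces of type $p$ with constant $T$ has explicit $(\delta,\eps)$ samplers with either of the following parameters:
\begin{itemize}
\item $D=O((T/\eps)^{p'}+\log(1/\delta)/\eps^2)$ samples, which is optimal, and $m+O(D\log^4D)$ random bits;
\item $\poly(T,1/\eps,\log(1/\delta))$ samples and $m+(1+\alpha)\log(1/\delta)+O(T^{p'+\alpha}\log(1/\eps))$ random bits.
\end{itemize}
\end{thm}

The term $T^{p'}\log(1/\eps)$ is unavoidable, up to subtracting the logarithm of the number of samples. A space with no type $p>1$ has no sampler that reads less than half of the domain. So these results cover every normed space in which the problem has a nontrivial solution (Section~\ref{sec:lower}).

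\subsection{Super-expanders}

The main step towards Theorem~\ref{thm:intro} is to build graphs that expand for vector-valued functions. Such graphs have a history of their own in metric geometry.

\begin{defn}\label{def:gamma}
The \emph{Poincar\'e constant} $\gamma(\Gamma,X)$ of a regular multigraph $\Gamma$ in a normed space $X$ is the least $\gamma$ such that every $X$-valued function $f$ on the vertices satisfies
\[
\E_{x,y}\norm{f(x)-f(y)}^2\le\gamma\E_{x\sim y}\norm{f(x)-f(y)}^2 .
\]
On the left $x,y$ are independent uniform vertices, and on the right $(x,y)$ is a uniform edge.
\end{defn}

Arbitrarily large graphs of bounded degree whose Poincar\'e constants stay bounded in each uniformly convex space are called \emph{super-expanders}. Lafforgue \cite{Laf08} constructed the first ones from lattices in $SL_3(\mathbb Q_p)$, and then extended his result to all spaces of nontrivial type \cite{Laf09}. Mendel and Naor \cite{MN14} gave a combinatorial construction. It combines the zig-zag product of Reingold, Vadhan, and Wigderson \cite{RVW02} with base graphs whose analysis relies on Pisier's $K$-convexity theory \cite{Pis82}. Their Poincar\'e inequality covers uniformly convex spaces. For nontrivial type they obtain coarse non-embeddability by interleaving different families.

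Good quantitative bounds are known in restricted classes, such as $\ell_r$ \cite{Mat97} and spaces with an unconditional basis \cite{ADTT24}. We know of no earlier bound that is polynomial in the type constant of a general space. We obtain one with the optimal exponent.

\begin{thm}[Informal version of Theorem~\ref{thm:super} and Proposition~\ref{prop:superlower}]
For every $m$ there is an explicit $5$-regular multigraph $\Gamma_m$ on $\zo^m$ such that, for each fixed $p\in(1,2]$ and every space $X$ of type $p$ with constant $T$,
\[
\gamma(\Gamma_m,X)=O\bigl(T^{2p'}\log^8(2T)\bigr).
\]
For every family of bounded degree and unbounded size, the bound must be $\Omega(T^{2p'})$.
\end{thm}

Both results are proved by measuring the error of a sampler as the norm of its averaging operator on mean-zero functions in $L_q(X)$. This is stronger than Definition~\ref{def:sampler}, and it composes better: errors multiply in series, and a bound can be applied to one block of variables while the others are held fixed. Once the error is small, the usual composition rules for samplers and expanders all go through (Section~\ref{sec:mixers}). The difficulty is to get started. Independent sampling has small error, but its input is $\nu$ times as long as its output. We need a map whose input is only slightly longer than its output, and whose seed is much shorter.

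Section~\ref{sec:table} supplies this map. Part of the input is read as a table with $j$ rows of $\nu$ short strings. To a short block of the remaining input we add, modulo $2$, one entry from each row. Each row acts as $\nu$ independent samples, so the error decays exponentially in $j$, while the table grows only linearly. We then use the \emph{same} table for a very large number of blocks. Each block hides the entries added to it, so the table can be reused, and the exponentially small error pays for summing over the blocks. The table is now a small fraction of the input.

Adding one entry from each row of a random table goes back to Maurer's cipher in the bounded storage model \cite{Mau92}. The exponential decay is the submultiplicativity of type constants used by Pisier \cite{Pis73}. Reusing a source with fresh seeds is in the spirit of Wigderson and Zuckerman \cite{WZ99}. To our knowledge, their combination into a base graph for arbitrary norms is new.

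\subsection{Future directions}

Our bounds are not tight. Theorem~\ref{thm:intro} spends $O(\log^4\nu)$ bits per sample, and we do not know whether any growing factor is necessary. The same question applies to the logarithms in the Poincar\'e constant.

We also achieve nearly optimal randomness and nearly optimal sample complexity in different constructions. For matrices, Cheng and Wu \cite{CW26} achieve both together, so their result remains stronger in that space. It would be interesting to decide whether both can be achieved for all spaces of type $2$.

\section{Preliminaries}
\subsection{Vector-valued norms and type}

Logarithms are in base $2$, and normed spaces are real and nonzero. Variables range uniformly and independently over finite sets. For an $X$-valued function $f$ of one or more variables and $1\le q<\infty$, we write $\norm f_q=(\E\norm f^q)^{1/q}$.

We use two facts repeatedly. First, by convexity, averaging over some of the variables does not increase $\norm\cdot_q$. Hence subtracting such an average at most doubles it. Second, suppose that $\norm{g(u,\cdot)}_q\le\lambda\norm{f(u,\cdot)}_q$ for every $u$. Averaging the $q$-th powers gives $\norm g_q\le\lambda\norm f_q$. We call this applying the bound \emph{fibrewise}.

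\begin{defn}\label{def:type}
Let $1<p\le2$. The \emph{type $p$ constant} $T_p(X)\in[1,\infty]$ is the least $T$ such that
\[
\Bigl(\E_\sigma\Bigl\lVert\sum_i\sigma_ix_i\Bigr\rVert^p\Bigr)^{1/p}\le T\Bigl(\sum_i\norm{x_i}^p\Bigr)^{1/p}
\]
for every finite sequence $x_i\in X$, where the $\sigma_i$ are independent uniform signs. The space has \emph{nontrivial type} if $T_p(X)<\infty$ for some $p>1$.
\end{defn}

Throughout, $p'=p/(p-1)\ge2$. Constants hidden by $O(\cdot)$ and $\poly(\cdot)$ may depend on $p$ and $\alpha$ when these appear in a statement, and on nothing else.

\begin{exmp}\label{ex:type}
The following facts are standard (see \cite{LT91}). We have $T_p(\ell_p)=1$. For $r\ge2$, Khintchine's inequality gives $T_2(\ell_r)\le\sqrt r$, and interpolation with the triangle inequality gives $T_p(\ell_r)\le r^{1/p'}$. If $X$ does not have nontrivial type, then by a theorem of Pisier \cite{Pis73} it contains, for every $k$, vectors $v_1,\dots,v_k$ of norm at most $1$ with $\norm{\sum_ic_iv_i}\ge\frac12\sum_i|c_i|$ for all scalars $c_i$.
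\end{exmp}

\subsection{Independent samples}

Our benchmark is the following quantity.

\begin{defn}
The \emph{sampling error} $\tau_{\nu,q}(X)$ is the least $\tau$ such that, for every $m$ and every mean-zero $f:\zo^m\to X$,
\[
\Bigl(\E_{z_1,\dots,z_\nu}\Bigl\lVert\frac1\nu\sum_{i=1}^\nu f(z_i)\Bigr\rVert^q\Bigr)^{1/q}\le\tau\norm f_q .
\]
\end{defn}

Type enters our constructions only through the next lemma, which is well known.

\begin{lem}\label{lem:iid}
There is a universal constant $C_0\ge1$ such that for all $q\ge2$,
\[
\tau_{\nu,q}(X)\le C_0\bigl(T_p(X)\,\nu^{-1/p'}+\sqrt{q/\nu}\bigr).
\]
\end{lem}
\begin{proof}
Let $f$ have mean zero. By symmetrization, $\norm{\sum_if(z_i)}_q\le2\norm{\sum_i\sigma_if(z_i)}_q$. Fix the $z_i$, and put $x_i=f(z_i)$ and $N(\sigma)=\norm{\sum_i\sigma_ix_i}$. Changing $\sigma_i$ changes $N$ by at most $2\norm{x_i}$. The bounded differences inequality \cite{McD89} therefore gives
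\[
\Pr[\,|N-\E N|>u\,]\le2\exp\Bigl(-u^2\big/\,2\textstyle\sum_i\norm{x_i}^2\Bigr).
\]
Integrating this bound, and bounding $\E N$ by type, we get
\[
(\E N^q)^{1/q}\le T_p(X)\Bigl(\sum_i\norm{x_i}^p\Bigr)^{1/p}+O(\sqrt q)\Bigl(\sum_i\norm{x_i}^2\Bigr)^{1/2}.
\]
For $r\in\{p,2\}$ we have $r\le q$, so $(\sum_i\norm{x_i}^r)^{1/r}\le\nu^{1/r}(\frac1\nu\sum_i\norm{x_i}^q)^{1/q}$. The right side has $L_q$ norm $\nu^{1/r}\norm f_q$ as a function of the $z_i$. Dividing by $\nu$ finishes the proof.
\end{proof}

\section{Mixers}\label{sec:mixers}
\subsection{Definitions}

It is convenient to write a sampler in the syntax of a randomness extractor, with the index of the sample as a second argument.

\begin{defn}
A \emph{mixer} is a map $E:\zo^n\times\zo^d\to\zo^m$ such that $E(x,s)$ is uniform for uniform $x$ and every fixed $s$. Its \emph{seed length} is $d$ and its \emph{loss} is $n-m$. Its averaging operator is
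\[
A_Ef(x)=\E_sf(E(x,s)).
\]
Its \emph{error} $\lambda_{X,q}(E)$ is the least $\lambda$ such that $\norm{A_Ef}_q\le\lambda\norm f_q$ for all mean-zero $f:\zo^m\to X$.
\end{defn}

The operator $A_E$ preserves means and does not increase $\norm\cdot_q$, so the error is always at most $1$. A mixer of loss zero is called \emph{balanced}. In that case every $E(\cdot,s)$ is a permutation. Adding unused bits to the seed does not change the error. A mixer is \emph{explicit} if it is computable in time polynomial in $n+d$. For a balanced mixer we require the same of the inverse permutations.

\begin{exmp}\label{ex:iid}
Let $\nu$ be a power of two. Independent sampling is the mixer $I_m((z_1,\dots,z_\nu),i)=z_i$ with $z_i\in\zo^m$. It has seed length $\log\nu$ and error at most $\tau_{\nu,q}(X)$.
\end{exmp}

\begin{lem}\label{lem:markov}
Let $E$ be a mixer with $\lambda_{X,q}(E)\le\eps/4$, where $q\ge\max\{1,\log(1/\delta)\}$. Then $x\mapsto(E(x,s))_s$ is a $(\delta,\eps)$ $X$-sampler with $2^d$ samples. Its guarantee holds for every $f$ with $\norm f_q\le1$.
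\end{lem}
\begin{proof}
The error of the sampler is $A_E(f-\E f)$, whose $L_q$ norm is at most $\eps/2$. By Markov's inequality, its norm exceeds $\eps$ with probability at most $2^{-q}$.
\end{proof}

\subsection{Composition}

From now on we fix $X$ and $q$ and write $\lambda(E)$ for $\lambda_{X,q}(E)$. The operations below do not depend on this choice. They are the familiar ones for samplers \cite{BR94,Gol11,XZ25} and expanders \cite{RVW02}, and we only need to check that their analysis survives in $L_q(X)$. In each case it is immediate that the result is a mixer.

\begin{lem}[Series]\label{lem:series}
If $E(x,(s_1,s_2))=E_2(E_1(x,s_1),s_2)$, then $\lambda(E)\le\lambda(E_1)\lambda(E_2)$.
\end{lem}
\begin{proof}
We have $A_E=A_{E_1}A_{E_2}$, and $A_{E_2}$ maps mean-zero functions to mean-zero functions.
\end{proof}

\begin{lem}[Subsampling]\label{lem:sub}
Suppose that the output length of $E_2$ is the seed length of $E_1$, and let $E((x,y),t)=E_1(x,E_2(y,t))$. Then
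\[
1+\lambda(E)\le(1+\lambda(E_1))(1+\lambda(E_2)).
\]
\end{lem}
\begin{proof}
Let $f$ have mean zero, and put $g(x,s)=f(E_1(x,s))-A_{E_1}f(x)$. Then $\norm g_q\le(1+\lambda(E_1))\norm f_q$, and $g(x,\cdot)$ has mean zero for each $x$. Moreover,
\[
A_Ef(x,y)=A_{E_1}f(x)+\E_tg(x,E_2(y,t)).
\]
The first term has norm at most $\lambda(E_1)\norm f_q$. Applying the bound for $E_2$ fibrewise, the second has norm at most $\lambda(E_2)\norm g_q$.
\end{proof}

\begin{lem}[Tensor product]\label{lem:tensor}
Let $G_1,G_2$ be balanced, and let $(G_1\otimes G_2)((x_1,x_2),(s_1,s_2))=(G_1(x_1,s_1),G_2(x_2,s_2))$. Then $\lambda(G_1\otimes G_2)\le\lambda(G_1)+2\lambda(G_2)$.
\end{lem}
\begin{proof}
Write a mean-zero $f$ as $f_1+f_2$, where $f_1(x_1)=\E_{x_2}f(x_1,x_2)$. The operator sends $f_1$ to $A_{G_1}f_1$, of norm at most $\lambda(G_1)\norm f_q$. The function $f_2$ has norm at most $2\norm f_q$, and has mean zero in $x_2$ for each $x_1$. Applying $G_2$ fibrewise bounds its image by $2\lambda(G_2)\norm f_q$, and applying $G_1$ afterwards does not increase the norm.
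\end{proof}

The last operation is the zig-zag product. We use the operator decomposition of \cite{RVW02,RV05}, which needs no orthogonality.

\begin{lem}[Zig-zag product]\label{lem:zigzag}
Let $G$ be balanced on $k$ bits with seed length $d$, and let $H$ be balanced on $d$ bits with seed length $h$. Define
\[
Z((v,c),(t_1,t_2))=\bigl(G(v,c'),\,H(c',t_2)\bigr),\qquad\text{where }c'=H(c,t_1).
\]
Then $Z$ is balanced on $k+d$ bits, has seed length $2h$, and satisfies $\lambda(Z)\le\lambda(G)+4\lambda(H)$.
\end{lem}
\begin{proof}
For a fixed seed, $Z$ is a composition of three permutations. On functions of $(v,c)$, let $M$ apply $A_H$ in the variable $c$, let $P$ average over $c$, and let $\Pi g(v,c)=g(G(v,c),c)$. None of these increases $\norm\cdot_q$, and
\[
A_Z=M\Pi M=P\Pi P+(M-P)\Pi P+M\Pi(M-P).
\]
For every $g$ we have $(M-P)g=M(g-Pg)$, which has norm at most $2\lambda(H)\norm g_q$ by the fibrewise bound. This handles the last two terms. Finally $P\Pi Pf=A_G(Pf)$, which has norm at most $\lambda(G)\norm f_q$ when $f$ has mean zero.
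\end{proof}

\section{A mixer from table lookups}\label{sec:table}

Fix $\nu=2^a$ with $a\ge1$, and write $\tau=\tau_{\nu,q}(X)$. For positive integers $j$ and $b$, a \emph{table} is an array $w=(w_{l,i})$ of strings $w_{l,i}\in\zo^b$, indexed by $l\in[j]$ and $i\in[\nu]$. For $s\in[\nu]^j$, let
\[
\Tab(w,s)=w_{1,s_1}\oplus\cdots\oplus w_{j,s_j}.
\]

\subsection{One block}

\begin{lem}\label{lem:oneblock}
Let $f:\zo^b\to X$ have mean zero, and let $F(x,w)=\E_sf(x\oplus\Tab(w,s))$. Then $\norm F_q\le\tau^j\norm f_q$.
\end{lem}
\begin{proof}
Write $w_l$ for the $l$-th row of the table. Put $F_0=f$ and
\[
F_l(x,w_1,\dots,w_l)=\frac1\nu\sum_{i=1}^\nu F_{l-1}(x\oplus w_{l,i},w_1,\dots,w_{l-1}),
\]
so that $F_j=F$. By induction, $F_l$ has mean zero in $x$ for every fixed table.

Fix $x$ and $w_1,\dots,w_{l-1}$. The function $z\mapsto F_{l-1}(x\oplus z,w_1,\dots,w_{l-1})$ has mean zero, and $F_l$ is its average over the $\nu$ independent uniform points $w_{l,1},\dots,w_{l,\nu}$. Hence
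\[
\E_{w_l}\norm{F_l(x,w_1,\dots,w_l)}^q\le\tau^q\E_z\norm{F_{l-1}(z,w_1,\dots,w_{l-1})}^q .
\]
Averaging over the fixed variables gives $\norm{F_l}_q\le\tau\norm{F_{l-1}}_q$.
\end{proof}

\subsection{Many blocks with one table}

Split $x\in\zo^m$ into $K=\lceil m/b\rceil$ blocks $x_1,\dots,x_K$. All have length $b$, except that the last may be shorter. For seeds $s^1,\dots,s^K\in[\nu]^j$, define
\[
B_m\bigl((x,w),(s^1,\dots,s^K)\bigr)=\bigl(x_1\oplus\Tab(w,s^1),\ \dots,\ x_K\oplus\Tab(w,s^K)\bigr),
\]
where table entries are truncated to the length of the block. This is an explicit mixer with seed length $Kja$. Its loss is $j\nu b$, however many blocks there are.

\begin{thm}\label{thm:blocks}
The mixer $B_m$ has error at most $2K\tau^j$.
\end{thm}
\begin{proof}
Let $f$ have mean zero. Let $\bar f_k$ be the average of $f$ over the blocks after the $k$-th, so that $\bar f_0=0$ and $\bar f_K=f$. Then $f=\sum_{k=1}^Kf_k$ with $f_k=\bar f_k-\bar f_{k-1}$. The function $f_k$ has norm at most $2\norm f_q$ and depends only on the first $k$ blocks. It has mean zero in the $k$-th block for every value of the earlier ones. It suffices to show that $\norm{A_{B_m}f_k}_q\le\tau^j\norm{f_k}_q$.

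The function $A_{B_m}f_k$ is the average, over $s^1,\dots,s^{k-1}$, of the functions
\[
g(x,w)=\E_{s^k}f_k\bigl(u_1,\dots,u_{k-1},\,x_k\oplus\Tab(w,s^k)\bigr),\qquad u_i=x_i\oplus\Tab(w,s^i).
\]
By the triangle inequality, we may bound $\norm g_q$ for fixed $s^1,\dots,s^{k-1}$. With these seeds fixed, the map
\[
(x_1,\dots,x_{k-1},x_k,w)\mapsto(u_1,\dots,u_{k-1},x_k,w)
\]
is a bijection. So $u=(u_1,\dots,u_{k-1})$ is uniform and independent of $(x_k,w)$. For each value of $u$, apply Lemma~\ref{lem:oneblock} to the mean-zero function $f_k(u,\cdot)$, using the truncated table if the block is short. Fibrewise, this gives $\norm g_q\le\tau^j\norm{f_k}_q$.
\end{proof}

For the rest of the paper, we fix
\begin{equation}\label{eq:params}
j=4a+20,\qquad b=32ja,\qquad\beta=j\nu b=O(\nu\log^3\nu),\qquad\eta=\frac{\tau}{1024\nu^2}.
\end{equation}
The first three depend only on $\nu$. The quantity $\eta$ is used only in the analysis.

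\begin{cor}\label{cor:params}
Let $1\le m\le16\beta$. The mixer $B_m$ has loss $\beta$ and seed length at most $\beta/2$. If $m>b$, its seed length is at most $m/16$. If $\tau\le1/2$, its error is at most $\eta$.
\end{cor}
\begin{proof}
We have $K\le16j\nu$, so $Kja\le16j^2a\nu=\beta/2$. If $m>b$, then $K\le2m/b$ and $Kja\le m/16$. If $\tau\le1/2$, then since $j\le2^{a+4}$,
\[
2K\tau^j\le32j\nu\,2^{1-j}\tau=j\,2^{-3a-14}\tau\le2^{-2a-10}\tau=\eta.\qedhere
\]
\end{proof}

\section{Constructions of samplers}
\subsection{Balanced mixers of every size}

We first remove the loss, and then reach all output lengths by the recursion of Reingold, Vadhan, and Wigderson \cite{RVW02}.

\begin{lem}\label{lem:base}
For $0\le m\le16\beta$, there is an explicit balanced mixer $H_m$ on $m$ bits with seed length $2\beta$. If $\tau\le1/2$, its error is at most $\eta$.
\end{lem}
\begin{proof}
If $m\le\beta$, add the first $m$ bits of the seed to the input. This has error zero. Otherwise, read the input as $(x,w)$ with $w\in\zo^\beta$, and let
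\[
H_m((x,w),(s,r))=\bigl(B_{m-\beta}((x,w),s),\ w\oplus r\bigr),\qquad r\in\zo^\beta .
\]
The seed has at most $3\beta/2$ bits, and we pad it. Given the seed, we can recover $w$ and then $x$ from the output, so this is an efficiently invertible permutation. Also $A_{H_m}f=A_{B_{m-\beta}}\bar f$, where $\bar f$ is the average of $f$ over its last $\beta$ bits. Corollary~\ref{cor:params} gives the error bound.
\end{proof}

\begin{thm}\label{thm:balanced}
For every $m\ge0$, there is an explicit balanced mixer $G_m$ on $m$ bits with seed length $4\beta$. It depends only on $m$ and $\nu$. If $\tau\le1/2$, its error is at most $5\eta$.
\end{thm}
\begin{proof}
For $m<16\beta$, take $H_m$ with a padded seed. For $m\ge16\beta$, write $m-16\beta=m_1+m_2$ with $|m_1-m_2|\le1$. Let $G'$ consist of two copies of $G_{m_1}\otimes G_{m_2}$ in series. It is balanced on $m-16\beta$ bits and has seed length $16\beta$. By induction and Lemmas~\ref{lem:series} and~\ref{lem:tensor}, its error is at most $(15\eta)^2\le\eta$.

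Let $G_m$ be the zig-zag product of $G'$ with $H_{16\beta}$. By Lemma~\ref{lem:zigzag}, it is balanced on $m$ bits, has seed length $4\beta$, and has error at most $\eta+4\eta$. Evaluating or inverting $G_m$ takes four recursive calls on at most $m/2$ bits, and polynomial additional work. The total time is therefore polynomial in $m+\beta$.
\end{proof}

\subsection{Optimal sample complexity}

The mixer $G_m$ has too many seeds. We subsample them repeatedly with the table mixer, until the seed is so short that independent sampling is affordable.

\begin{thm}\label{thm:main}
For every $m\ge1$ and every power of two $\nu\ge2$, there is an explicit mixer $E_{m,\nu}$ with output length $m$, seed length $\log\nu$, and loss $O(\nu\log^4\nu)$, such that
\[
\lambda_{X,q}(E_{m,\nu})\le2\,\tau_{\nu,q}(X)
\]
for every normed space $X$ and every $q\ge1$. If $\tau_{\nu,q}(X)\le1/2$, the factor $2$ can be replaced by $1+1/\nu$.
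\end{thm}
\begin{proof}
Start from $G_m$, whose seed length is $d_0=4\beta$. As long as the current seed length $d_i$ exceeds $b$, subsample with $B_{d_i}$ as in Lemma~\ref{lem:sub}. By Corollary~\ref{cor:params}, this adds $d_i+\beta$ bits to the input and leaves a seed of length $d_{i+1}\le d_i/16$. Since $d_0/b=4j\nu\le16^{a+1}$, the process stops after $L\le a+1$ steps with $d_L\le b$. Finally, subsample with the mixer $I_{d_L}$ of Example~\ref{ex:iid}.

The result is explicit and has seed length $a=\log\nu$. Its loss is
\[
\sum_{i<L}(d_i+\beta)+\nu d_L\le5\beta+(a+1)\beta+\beta=O(\nu\log^4\nu).
\]

No step of the construction refers to $X$ or $q$. Now fix them, and let $\tau=\tau_{\nu,q}(X)$. If $\tau>1/2$, there is nothing to prove, because every mixer has error at most $1$. Otherwise, Lemma~\ref{lem:sub}, Corollary~\ref{cor:params} and Theorem~\ref{thm:balanced} give
\[
1+\lambda(E_{m,\nu})\le(1+5\eta)(1+\eta)^L(1+\tau)\le e^{(a+6)\eta}(1+\tau).
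\]
Since $a+6\le4\nu$, the exponent is at most $\tau/(256\nu)$. The right side is thus at most $(1+\tau/(128\nu))(1+\tau)\le1+(1+1/\nu)\tau$.
\end{proof}

In the rest of this section, $p\in(1,2]$ and $\alpha>0$ are constants, $T\ge1$, and $0<\eps,\delta\le1/2$.

\begin{cor}\label{cor:optimal}
For every $m$, there is an explicit sampler with
\[
D=O\bigl((T/\eps)^{p'}+\log(1/\delta)/\eps^2\bigr)
\]
samples and randomness complexity $m+O(D\log^4D)$ that is a $(\delta,\eps)$ $X$-sampler for every $X$ with $T_p(X)\le T$.
\end{cor}
\begin{proof}
Let $q=\max\{2,\log(1/\delta)\}$. Let $D$ be the least power of two that is at least $(16C_0T/\eps)^{p'}$ and at least $(16C_0)^2q/\eps^2$. Then $\tau_{D,q}(X)\le\eps/8$ by Lemma~\ref{lem:iid}. Apply Theorem~\ref{thm:main} and Lemma~\ref{lem:markov}.
\end{proof}

\subsection{Fewer random bits}

Placing several small mixers in series makes the loss logarithmic in $1/\eps$. In the next statement, small $\alpha$ favors the number of samples and large $\alpha$ favors the loss.

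\begin{prop}\label{prop:power}
Let $q\ge2$ and $R=(T+\sqrt q)^{p'}$. For every $m$, there is an explicit mixer $E$ with output length $m$, with $O(R\,\eps^{-(1+\alpha)p'})$ seeds, and with loss $O(R^{1+3/\alpha}\log(1/\eps))$, such that $\lambda_{X,q}(E)\le\eps$ whenever $T_p(X)\le T$.
\end{prop}
\begin{proof}
Put $c=2C_0(T+\sqrt q)$. By Lemma~\ref{lem:iid} and $p'\ge2$, the mixers of Theorem~\ref{thm:main} have error at most $c\,\nu^{-1/p'}$. Let
\[
r=\max\Bigl\{1,\Bigl\lfloor\frac{\alpha\log(1/\eps)}{\log(2c)}\Bigr\rfloor\Bigr\},
\]
and let $\nu$ be the least power of two that is at least $(c\,\eps^{-1/r})^{p'}$. Place $r$ of these mixers in series, choosing the output length of each to be the input length of the next. Each has error at most $\eps^{1/r}$, so the total error is at most $\eps$ by Lemma~\ref{lem:series}.

We have $\nu\le(2c\,\eps^{-1/r})^{p'}$ and $(2c)^r\le2c\,\eps^{-\alpha}$. So the number of seeds is $\nu^r\le(2c)^{p'}\eps^{-(1+\alpha)p'}$. Since $r\ge\alpha\log(1/\eps)/(2\log(2c))$, we also have $\eps^{-1/r}\le(2c)^{2/\alpha}$, and hence $\nu=O(R^{1+2/\alpha})$. The loss is $O(r\nu\log^4\nu)$, which is within the stated bound.
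\end{proof}

Taking $q=\max\{2,\log(1/\delta)\}$, applying Lemma~\ref{lem:markov}, and rescaling $\alpha$ gives the following.

\begin{cor}\label{cor:tradeoff}
Let $R=(T+\sqrt{\log(1/\delta)})^{p'}$. For every $m$, there is an explicit sampler with $O(R/\eps^{p'+\alpha})$ samples and randomness complexity $m+\poly(R)\log(1/\eps)$ that is a $(\delta,\eps)$ $X$-sampler whenever $T_p(X)\le T$.
\end{cor}

To get nearly optimal dependence on $\delta$, we choose the inputs of a mixer with a scalar sampler, as Xun and Zuckerman \cite{XZ25} do for matrices. We use Agrawal's sampler for subexponential functions \cite[Theorem~6.1]{Agr19}, in the following form.

\begin{thm}[\cite{Agr19}]\label{thm:scalar}
Fix constants $C\ge1$ and $\alpha>0$. For all $n,\eps,\delta$, there is an explicit sampler for the domain $\zo^n$ with $\poly(1/\eps,\log(1/\delta))$ samples and randomness complexity $n+(1+\alpha)\log(1/\delta)+O(1)$ with the following property. For every $\phi:\zo^n\to\R$ with $\E e^{|\phi|/2}\le C$, the sample average is within $\eps$ of $\E\phi$ with probability at least $1-\delta$.
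\end{thm}

\begin{thm}\label{thm:fewbits}
For every $m$, there is an explicit sampler with $\poly(T,1/\eps,\log(1/\delta))$ samples and randomness complexity
\[
m+(1+\alpha)\log(1/\delta)+O\bigl(T^{p'+\alpha}\log(1/\eps)\bigr)
\]
that is a $(\delta,\eps)$ $X$-sampler whenever $T_p(X)\le T$. Its guarantee holds for every $f$ with $\E e^{\norm f/2}\le2$.
\end{thm}
\begin{proof}
Let $E$ be the mixer of Proposition~\ref{prop:power} with $q=2$, with error $\eps/12$, and with $3p'/\alpha$ in place of $\alpha$. Its input length is $n=m+O(T^{p'+\alpha}\log(1/\eps))$. Use Theorem~\ref{thm:scalar} with accuracy $\eps/2$ to choose $x_1,\dots,x_k\in\zo^n$, and output all the points $E(x_i,s)$.

Suppose that $\E e^{\norm f/2}\le2$, which holds in particular if $\norm{f(z)}\le1$ everywhere. From $e^{u/2}\ge1+u^2/8$ for $u\ge0$, we get $\norm f_2\le3$. Let $\phi(x)=\norm{A_Ef(x)-\E f}$. Then $\E\phi\le(\eps/12)\cdot6=\eps/2$. Also $\phi(x)\le3+\E_s\norm{f(E(x,s))}$, so $\E e^{\phi/2}\le2e^{3/2}$ by Jensen's inequality. The error of the sampler is at most $\frac1k\sum_i\phi(x_i)$. With probability at least $1-\delta$, this is at most $\E\phi+\eps/2\le\eps$.
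\end{proof}

\subsection{Lower bounds}\label{sec:lower}

The terms involving $\log(1/\delta)$ are already necessary for scalar functions \cite{CEG95}. Here we account for the terms that depend on the space.

\begin{prop}\label{prop:samplelower}
Consider a sampler with $D\le2^{m-1}$ samples, and let $\eps\le1/4$ and $\delta<1$.
\begin{enumerate}
\item If $X$ does not have nontrivial type, it is not a $(\delta,\eps)$ $X$-sampler.
\item If it is a $(\delta,\eps)$ $X$-sampler for every $X$ with $T_p(X)\le T$, then $D\ge\frac14(T/2\eps)^{p'}$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix any outcome of the sampler. Let $S$ be the set of sampled points, and let $y\in\R^{\zo^m}$ be the empirical distribution minus the uniform distribution. Then $\sum_{z\in S}y_z\ge1/2$, and so $\norm y_1\ge1$. For the first claim, let $f(z)=v_z$ with the vectors of Example~\ref{ex:type}. The error is always at least $1/2$.

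For the second, let $k=\lfloor T^{p'}\rfloor$. Give $\R^{\zo^m}$ the norm
\[
\norm x=\max_{\mathcal P}\Bigl(\sum_{A\in\mathcal P}\Bigl(\sum_{z\in A}|x_z|\Bigr)^p\Bigr)^{1/p},
\]
where $\mathcal P$ ranges over partitions of $\zo^m$ into sets of size at most $k$. This norm lies between the $\ell_p$ norm and $k^{1/p'}$ times the $\ell_p$ norm, so its type $p$ constant is at most $T$. Let $f(z)$ be the $z$-th basis vector, which has norm $1$. The error vector is $y$. Splitting $S$ into at most $\lceil D/k\rceil$ parts and applying H\"older's inequality gives $\norm y\ge\frac12\lceil D/k\rceil^{-1/p'}$. Therefore $\lceil D/k\rceil\ge(2\eps)^{-p'}\ge4$, and $D\ge\frac k2(2\eps)^{-p'}\ge\frac14(T/2\eps)^{p'}$.
\end{proof}

\begin{prop}\label{prop:randlower}
Let $r\ge2$, $\eps\le1/8$, and $D\le2^{m-2}$. Every $(1/4,\eps)$ $\ell_r$-sampler with $D$ samples has randomness complexity
\[
n\ge m+r\log(1/2\eps)-\log D-3 .
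\]
\end{prop}
\begin{proof}
Let $\Lambda=8D2^{n-m}$. Call a point \emph{heavy} if it occurs in $\Samp(x)$ for more than $\Lambda$ values of $x$. At most a $1/8$ fraction of the points are heavy. Apply the sampler to their indicator function, multiplied by a unit vector. We find that for at least $3/4$ of the inputs $x$, at most $1/4$ of the samples are heavy. Call these inputs good.

Define $f(z)\in\ell_r(\zo^n)$ by setting $f(z)_x=\Lambda^{-1/r}$ if $z$ is not heavy and occurs in $\Samp(x)$, and $f(z)_x=0$ otherwise. Then $\norm{f(z)}\le1$. On a good input $x$, coordinate $x$ of the sample average is at least $\frac34\Lambda^{-1/r}$. The same coordinate of $\E f$ is at most $D2^{-m}\Lambda^{-1/r}\le\frac14\Lambda^{-1/r}$. So the error is at least $\frac12\Lambda^{-1/r}$ with probability at least $3/4$. This forces $\Lambda\ge(2\eps)^{-r}$.
\end{proof}

\begin{rmrk}\label{rem:linear}
Taking $r=T^{p'}$ and using Example~\ref{ex:type} shows that the dependence on $T$ and $\eps$ in Theorem~\ref{thm:fewbits} is nearly optimal. Next take $r=c\nu$, for a small constant $c$ and large $\nu$. Lemma~\ref{lem:iid} gives $\tau_{\nu,2}(\ell_r)\le1/64$. By Lemma~\ref{lem:markov}, a mixer with the guarantee of Theorem~\ref{thm:main} is then a $(1/4,1/8)$ $\ell_r$-sampler. Its loss must therefore be $\Omega(\nu)$ whenever $2^m\ge4\nu$.
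\end{rmrk}

\section{Constructions of super-expanders}

Theorem~\ref{thm:balanced} gives one family of expanders for each $\nu$, with degree depending on $\nu$. We now merge all these families into one graph of degree $5$. The leading bits of a vertex will specify both the family and the seed.

For $a\ge1$, let $G^{(a)}_k$ be the balanced mixer of Theorem~\ref{thm:balanced} on $k$ bits for $\nu=2^a$. Let $d_a=O(2^aa^3)$ be its seed length. Let $\kappa(a)$ be the binary expansion of $a$ preceded by $\lfloor\log a\rfloor$ zeros. No string $\kappa(a)$ is a prefix of another, and $2^{-|\kappa(a)|}\ge1/(2a^2)$. Put $r_a=|\kappa(a)|+d_a$.

\begin{defn}
Define three permutations of $\zo^m$.
\begin{enumerate}
\item The map $\rho$ moves the first bit to the end.
\item The map $\varphi$ flips the first bit.
\item If $x=(\kappa(a),s,u)$ with $r_a<m$ and $|s|=d_a$, then $\psi(x)=(\kappa(a),s,G^{(a)}_{m-r_a}(u,s))$. All other strings are fixed by $\psi$.
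\end{enumerate}
The $5$-regular multigraph $\Gamma_m$ joins each $x$ to $\rho(x)$, $\rho^{-1}(x)$, $\varphi(x)$, $\psi(x)$ and $\psi^{-1}(x)$.
\end{defn}

Only values of $a$ with $2^a\le r_a<m$ are used, so neighbors can be computed in time $\poly(m)$.

\begin{thm}\label{thm:super}
Let $X$ be a normed space, and let $\nu\ge2$ be a power of two with $\tau_{\nu,2}(X)\le1/2$. Then for every $m$,
\[
\gamma(\Gamma_m,X)=O(\nu^2\log^8\nu).
\]
In particular, if $T_p(X)\le T$ for some $p>1$, then $\gamma(\Gamma_m,X)=O(T^{2p'}\log^8(2T))$.
\end{thm}
\begin{proof}
Write $\nu=2^a$ and $r=r_a$, and fix $f:\zo^m\to X$. For a permutation $\pi$, let $\Delta(\pi)=\norm{f\circ\pi-f}_2$. Permutations preserve $\norm\cdot_2$, so $\Delta(\pi^{-1})=\Delta(\pi)$ and $\Delta(\pi\pi')\le\Delta(\pi)+\Delta(\pi')$. Let $\Delta$ be the largest of $\Delta(\rho),\Delta(\varphi),\Delta(\psi)$. Then
\[
\Delta^2\le5\E_{x\sim y}\norm{f(x)-f(y)}^2\qquad\text{and}\qquad\E_{x,y}\norm{f(x)-f(y)}^2\le4\norm{f-\E f}_2^2 .
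\]
Since $ar=O(\nu\log^4\nu)$, it suffices to show that $\norm{f-\E f}_2=O(ar\Delta)$.

Let $k=\min\{r,m\}$. For $w\in\zo^k$, adding $w$ to the first $k$ bits is the permutation
\[
\rho^{-k}(\rho\varphi^{w_k})\cdots(\rho\varphi^{w_1}),
\]
a product of at most $3k$ generators. Let $g$ be the average of $f$ over the first $k$ bits. Averaging over $w$ gives
\[
\norm{f-g}_2\le3r\Delta .
\]
If $r\ge m$, then $g=\E f$ and we are done.

Otherwise, regard $g$ as a function of the last $m-r$ bits $u$, and write $G=G^{(a)}_{m-r}$. By the triangle inequality, $\norm{g\circ\psi-g}_2\le(6r+1)\Delta$. A uniform vertex begins with $\kappa(a)$ with probability at least $1/(2a^2)$. Conditioned on this event, $s$ and $u$ are uniform and independent. Hence
\[
\norm{A_Gg-g}_2^2\le\E_{u,s}\norm{g(G(u,s))-g(u)}^2\le2a^2(6r+1)^2\Delta^2 .
\]
By Theorem~\ref{thm:balanced}, $\lambda_{X,2}(G)\le1/2$, and so
\[
\norm{g-\E g}_2\le\norm{g-A_Gg}_2+\norm{A_G(g-\E g)}_2\le\norm{g-A_Gg}_2+\tfrac12\norm{g-\E g}_2 .
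\]
Thus $\norm{g-\E g}_2=O(ar\Delta)$. As $\E g=\E f$, the same bound follows for $\norm{f-\E f}_2$.

For the last claim, Lemma~\ref{lem:iid} allows us to take $\nu=O(T^{p'})$.
\end{proof}

The matching lower bound is the familiar dependence on $r$ for $\ell_r$ (cf.\ Matou\v sek \cite{Mat97}). We include the short proof.

\begin{prop}\label{prop:superlower}
Let $d,r\ge2$ be integers. Every $d$-regular multigraph $\Gamma$ with at least $2d^r$ vertices has $\gamma(\Gamma,\ell_r)\ge r^2/(8d^2)$. Since $T_p(\ell_r)\le r^{1/p'}$, the exponent $2p'$ in Theorem~\ref{thm:super} cannot be improved by any family of bounded degree and unbounded size.
\end{prop}
\begin{proof}
Index the coordinates by vertices, and let $f(x)_v=\max\{0,r-\operatorname{dist}(x,v)\}$. Each $f(x)$ has at most $d^r$ nonzero coordinates. Along an edge, at most $2d^r$ coordinates change, each by at most $1$. So every edge has $\norm{f(x)-f(y)}\le2d$. On the other hand, at least half of all pairs are at distance at least $r$. For such a pair, $f(x)$ and $f(y)$ differ by $r$ in coordinate $x$.
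\end{proof}

\end{document}
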